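\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\one}{\mathbf 1}

\title{Breaking the Linear Barrier for Bayesian Truthful Scheduling:\\ An $m^{1/2+o(1)}$ Bound for Subadditive Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dominant-strategy mechanisms for makespan minimization on $m$ unrelated machines have approximation ratio $\Theta(m)$, even with randomization. For Bayesian incentive compatible (BIC) mechanisms with arbitrary independent priors, the published bounds range from $4/3$ to linear in $m$. We construct an exactly BIC mechanism with ratio
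\[
\sqrt m\cdot 2^{O(\sqrt{\log m})}\cdot\log^{O(1)}(2\Delta)~,
\]
where $\Delta$ is the ratio of the largest optimal makespan under the prior to the expected optimal makespan. The guarantee holds for all monotone subadditive costs and does not depend on the number of jobs. We also prove a lower bound of $\Omega(\sqrt{m\ell}/\log^2m)$ for submodular costs with $\Delta=O(m2^\ell)$, for every $1\le\ell\le m^{1/3}$. Thus the optimal ratio for submodular and subadditive costs is $m^{1/2\pm o(1)}$ when $\Delta\le2^{m^{o(1)}}$, and some restriction on $\Delta$ is necessary for this conclusion.

The key ingredient is a \emph{simulated audit}. Each machine is paid for offering bundles that complete a schedule, and it must occasionally process the union of its bundles from about $\sqrt m$ simulated instances. A fixed-point argument turns this idea into a mechanism that assigns every job exactly once.
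\end{abstract}

\section{Introduction}

Nisan and Ronen~\cite{NR99} chose scheduling on unrelated machines to test whether mechanism design can optimize anything other than a sum. Each of $m$ machines privately knows its processing costs, and the designer wants to minimize the makespan. The VCG mechanism minimizes the total cost instead and loses a factor of $m$. Christodoulou, Koutsoupias, and Kov\'acs~\cite{CKK23} proved that no deterministic truthful mechanism does better. Recently, Wang, Xu, and Zhang~\cite{WXZ26}, Anastasiadis et al.~\cite{ACKKS26}, and Li~\cite{Li26} proved a lower bound of $(m+1)/2$ for mechanisms that are truthful in expectation. The loss under dominant strategies is therefore linear with or without randomization.

The standard remaining relaxation is Bayesian. Types are drawn independently from public distributions, and truthful reporting only has to be optimal in expectation over the other machines' types. Much less is known here. Mu'alem~\cite{Mua26} proved a lower bound of $4/3$. Daskalakis and Weinberg~\cite{DW15} compute a mechanism within a factor of $2$ of the best BIC mechanism, but this does not compare it with the optimal schedule. The published sublinear guarantees need symmetry between the machines or control of how often jobs share their fastest machine~\cite{CHMS13,GK17,Mua26}.

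We show that Bayesian incentives overcome the linear barrier without such assumptions, and even without additivity. Call $\Delta=\max\OPT/\E[\OPT]$ the \emph{dispersion} of the prior.

\begin{center}
\setlength{\fboxsep}{10pt}
\fbox{\begin{minipage}{0.85\linewidth}
{\centering\textbf{Our Result}\par}\smallskip
\emph{For monotone subadditive costs, any number of jobs, and any independent prior with dispersion $2^{m^{o(1)}}$, some BIC mechanism has approximation ratio $m^{1/2+o(1)}$. The exponent $1/2$ is optimal already for submodular costs.}
\end{minipage}}
\end{center}

The upper bound includes the additive model of Nisan and Ronen, with arbitrary correlations among the processing times of each machine. The condition on the dispersion is mild. For example, it holds whenever the positive values of $\OPT$ and the probability of a positive value are between $2^{-m^{o(1)}}$ and $2^{m^{o(1)}}$. It also cannot be dropped: at dispersion $2^{O(m^{1/3})}$, we prove a lower bound of $\Omega(m^{2/3}/\log^2m)$. Our lower bounds use nonadditive costs, so we do not determine the optimal ratio for additive costs.

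\subsection{Technical Overview}

This subsection is informal and ignores factors of $m^{o(1)}$. Suppose that the optimum is typically at most $1$. We ask each machine to \emph{offer} a family of bundles, and we choose a schedule made of offered bundles. The offers must be \emph{complete}, so that such a schedule usually exists. They must also be \emph{sound}, so that the chosen bundles are not too expensive.

\subsubsection{Using Rewards to Obtain Completeness}

Offering all bundles of cost at most $1$ increases a machine's cost by at most $1$. Suppose that we pay the machine $m$ times the probability that its offers complete a schedule. Then it withholds only about $1/m$ of this probability, which we can afford for each of the $m$ machines. To prevent an equilibrium in which nobody offers anything, we also evaluate machine $i$ on hybrid profiles in which machines $i+1,\ldots,m$ offer honestly.

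We cannot afford a reward of range $m$, and we do not need one. The total influence of $m$ independent types on a bounded function is about $\sqrt m$. A typical machine therefore moves the success probability by only $1/\sqrt m$. We use slope $m$ in a window of this width and let the slope decay outside it. The range of the reward is then about $\sqrt m$.

\subsubsection{Using Audits to Obtain Soundness}

A reward of slope $m$ tempts a machine to offer bundles of cost up to $m$. We therefore pay for a profile of the other machines only if the machine names a \emph{witness}, a bundle that completes a schedule on that profile. In an audit, we simulate $\sqrt m$ profiles and assign the union of their witnesses. By subadditivity, honest witnesses cost at most $\sqrt m$ in total. A witness of cost $z\gg\sqrt m$, used with small probability $\delta$, earns $m\delta$ and costs about $\sqrt m\,\delta z$. It is therefore unprofitable.

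The audits of different machines compete for the same jobs. We handle this by paying machines to \emph{reserve} heavily demanded jobs. A job that is reserved with high probability seldom appears in a witness. Random scores then resolve the remaining conflicts. The prices, scores, and strategies are all determined by one fixed point.

\subsection{Other Related Work}

\paragraph{Bayesian scheduling.}
Mu'alem and Schapira~\cite{MS07} gave the first Bayesian lower bound, $1.2$ for deterministic mechanisms. Chawla, Hartline, Malec, and Sivan~\cite{CHMS13} designed prior-independent mechanisms for a priori identical machines. Giannakopoulos and Kyropoulou~\cite{GK17} showed that VCG has ratio $O(\log m/\log\log m)$ for such machines with independent processing times. The Bayesian reductions of~\cite{HKM11,BH11} preserve welfare but do not control the makespan.

\paragraph{Nonadditive costs.}
Christodoulou, Koutsoupias, and Kov\'acs~\cite{CKK20} studied submodular scheduling and proved an $\Omega(\sqrt m)$ lower bound for deterministic dominant-strategy mechanisms. That bound does not apply to BIC mechanisms.

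\paragraph{Sources of the tools.}
Feige~\cite{Fei09} showed that conflicts among subadditive agents can be resolved at a constant loss. Our scores use the idea of bidding an independent copy of one's competition, due to Feldman, Fu, Gravin, and Lucier~\cite{FFGL13}, in the fixed-point form developed by Correa and Cristi~\cite{CC23}; see also~\cite{MNP26}. The $\sqrt m$ bound on total influence is classical in mechanism design~\cite{MP90,AS00}. Our lower bound sums incentive constraints around a cycle, as in Rochet~\cite{Roc87}.

\section{Preliminaries}

\paragraph{Instances and schedules.}
There are $m\ge2$ machines and a finite job set $J$. The type of machine $i$ is a cost function $c_i:2^J\to\mathbb R_{\ge0}$ with $c_i(\varnothing)=0$. It is monotone and subadditive: $c_i(S)\le c_i(S\cup S')\le c_i(S)+c_i(S')$. Examples are additive costs and \emph{batch costs} $c_i(S)=\max_{j\in S}p_{ij}$, both of which are submodular. A schedule partitions $J$ among the machines. A machine's load is the cost of its bundle, the makespan is the largest load, and $\OPT$ is the minimum makespan.

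\paragraph{Priors.}
The types are independent, and their distributions are public and finitely supported. We assume $\E[\OPT]>0$, since otherwise VCG is optimal. The dispersion is $\Delta=\max\OPT/\E[\OPT]$, with the maximum taken over the support.

\paragraph{Mechanisms and truthfulness.}
Each machine reports a type in its support, and the mechanism outputs a random schedule and payments. A machine's utility is its payment minus its load. The mechanism is \emph{BIC} if, when the others report truthfully, every type maximizes its expected utility by reporting truthfully. Adding a constant to the payments makes our mechanism individually rational, so we do not discuss participation further.

\paragraph{Approximation guarantee.}
The approximation ratio is the expected makespan divided by $\E[\OPT]$. VCG has ratio at most $m$.

\paragraph{Two standard facts.}
Kakutani's theorem states that a correspondence from a nonempty compact convex subset of a Euclidean space to itself has a fixed point if it has a closed graph and nonempty convex values. Hoeffding's lemma states that a mean-zero variable $X$ with values in an interval of length $a$ satisfies $\E e^{sX}\le e^{s^2a^2/8}$. We write $y^+=\max\{y,0\}$.

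\section{Proof Framework}
\label{sec:framework}

We define an auxiliary game, state two lemmas about its equilibrium, and derive the mechanism from them. Fix a sufficiently large absolute constant $C$, and set
\begin{gather*}
L=\lceil\log_2(2m\Delta)\rceil,\qquad \kappa=(\log_2m)^{-1/2},\qquad p=\frac1{CL},\qquad \phi=\frac1{C^{1/\kappa}L^2},\\
Q=\frac{3Cm^\kappa}{p^4\phi^2},\qquad \eta=\frac1{CL^2Q},\qquad \rho=\sqrt{m/\eta},\\
\lambda=\frac{\rho}{p^2\phi},\qquad \tau=\frac{C\lambda m^\kappa}{p\phi},\qquad \gamma=\frac{3\tau}p=Q\rho~.
\end{gather*}
Scale the costs so that $\E[\OPT]=\eta$. We will obtain expected makespan $O(\gamma)$, and hence ratio of order
\begin{equation}
\gamma/\eta=C^{3/2}L^3Q^{5/2}\sqrt m=\sqrt m\cdot2^{O(\sqrt{\log m})}\cdot L^{23}~.
\label{eq:ratio}
\end{equation}
In the rest of the upper-bound argument, hidden constants do not depend on $C$. If $\gamma/\eta\ge m$, then VCG suffices. We therefore assume $\gamma<m\eta$, which gives
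\[
1/\eta\le m,\qquad 1/p\le m,\qquad \rho L\le\gamma\le m\le\rho^2,\qquad 2m\le2^L~.
\]

\subsection{Offers, Witnesses, and Audits}

Let $\mathcal L=\{0,\ldots,L-1\}$ be the set of \emph{levels}. Level $k$ is meant for instances whose optimum is at most $2^k$.

\begin{definition}[Stance]
A \emph{stance} consists of a \emph{reserve} $Y\subseteq\mathcal L\times J$ and \emph{offers} $\mathcal A^0\subseteq\cdots\subseteq\mathcal A^{L-1}$. Each $\mathcal A^k$ is a nonempty family of job sets closed under taking subsets. For $0\le k\le L$, put $Y^k=\{j:(r,j)\in Y\text{ for some }r\le k\}$. The \emph{honest offers} of type $c$ are $\mathcal H_c^k=\{S:c(S)\le2^k\}$. Its \emph{honest stance} has these offers and an empty reserve.
\end{definition}

\paragraph{The base schedule.}
Fix a stance for every machine. A \emph{level-$k$ partition} is a partition $(B_1,\ldots,B_m)$ of $J\setminus\bigcup_iY_i^k$ with $B_i\in\mathcal A_i^k$. Level $k$ is \emph{feasible} if one exists. Removing newly reserved jobs from the parts shows that every level above a feasible level is feasible. Let $K$ be the least feasible level, with $K=L$ if there is none. The \emph{excess} of the profile is
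\[
2^K-1=\sum_{k\in\mathcal L}2^k\,\one[\text{level $k$ is infeasible}]~.
\]
If $K<L$, let $(B_i)_i$ be the first level-$K$ partition in a fixed order of all $m$-tuples of job sets. If $K=L$, put $B_i=\varnothing$. Give each job $j\in\bigcup_iY_i^K$ to the machine in the lexicographically smallest pair $(r,i)$ with $(r,j)\in Y_i$. For fixed reserves, a machine's share of these jobs grows with $K$. Its \emph{base bundle} $M_i$ is this share together with $B_i$.

\paragraph{Contexts and witnesses.}
A \emph{context} for machine $i$ is a profile of stances of the other machines. Given machine $i$'s stance, a \emph{witness} for context $\omega$ and level $k$ is its part in some level-$k$ partition. An \emph{action} is a stance together with a choice of at most one witness for each pair $(\omega,k)$. There are finitely many actions. Below we define two distributions on contexts, $\nu_i$ and $\hat\nu_i$.

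\paragraph{Audits.}
Each level $k$ has a \emph{reserve audit} and a \emph{witness audit}. Independently of the actions, at most one audit is held, and each level-$k$ audit is held with probability $p_k=p2^{-k}$. The total probability is at most $4p$. Machine $i$ has an \emph{audit set} $X_i$, defined as follows.
\begin{itemize}[itemsep=0pt]
\item If no audit is held, then $X_i=\varnothing$.
\item In the level-$k$ reserve audit, $X_i=Y_i^k$.
\item In the level-$k$ witness audit, draw an independent Poisson sample of contexts with intensity $\rho(\nu_i+\hat\nu_i)/p_k$. Then $X_i=Z_i^k$, the union of machine $i$'s level-$k$ witnesses for the sampled contexts.
\end{itemize}

Conflicts are resolved by scores in $\{0,\ldots,d\}$, where $d=\lceil\log_2(6|J|)\rceil$. For each audit, machine $i$ has a \emph{score law} on $\{0,\ldots,d\}^J$. Independently of everything else, it is \emph{privileged} with probability $\phi$. A privileged machine draws $t'$ from its score law and gives job $j$ the score $\min\{d,1+t'_j\}$. The other machines give every job the score $0$. Machine $i$'s \emph{threshold} $t_{ij}$ is the largest score for $j$ among the machines $i'\ne i$ with $j\in X_{i'}$, or $0$ if there is none. Let $R_i$ be the set of jobs on which machine $i$ beats all these machines, with ties broken by index.

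\paragraph{The final schedule.}
With $X_{-i}=\bigcup_{i'\ne i}X_{i'}$, machine $i$ receives
\[
O_i=(X_i\cap R_i)\cup(M_i\setminus X_{-i})~.
\]
These sets are disjoint. If $K<L$, they cover $J$, and we put $W=0$. If $K=L$, we partition the leftover jobs into sets $F_i$ minimizing
\[
W=\sum_i\bigl(c_i(O_i\cup F_i)-c_i(O_i)\bigr)~.
\]
Machine $i$ then also receives $F_i$ and pays the other machines' terms in this sum. In both cases, its load plus this payment equals $c_i(O_i)+W$. Restricting an optimal schedule to the leftover jobs gives $W\le m\OPT\le2^{L-1}$. Hence we always have
\begin{equation}
0\le W\le2^K-1~.
\label{eq:W}
\end{equation}

\subsection{The Auxiliary Game}

Each machine receives an independent \emph{permit} $P_i\subseteq\mathcal L\times J$, which contains each pair $(k,j)$ independently with probability $\xi(k,j)$. A strategy maps each type and permit to a distribution over actions with $Y\subseteq P_i$.

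\paragraph{Hybrids.}
Given weights $u_i(c_i)\in[0,1]$ with $\sum_i\E[u_i(c_i)]\le1$, we \emph{flag} each machine independently with probability $w_i=u_i(c_i)/(20L)$. Flags affect only simulated contexts. The \emph{state} $\theta_i$ of a machine consists of its type, permit, action, and flag. The states are independent. For $0\le r\le m$, the \emph{$r$-th hybrid} is the following profile:
\begin{itemize}[itemsep=0pt]
\item flagged machines take their honest stances;
\item unflagged machines $i\le r$ take their chosen stances;
\item unflagged machines $i>r$ keep their chosen reserves and make honest offers.
\end{itemize}
Let $\Phi_r$ be its excess. Let $\nu_i$ be the distribution of the other machines' chosen stances, and let $\hat\nu_i$ be the distribution of their stances in the $i$-th hybrid, which is the same as in the $(i-1)$-st. Let $\bar f$ be the expected excess of the chosen stances. Finally, let $g_i(c)$ be the expected excess of type $c$'s honest stance under $\nu_i$, plus its expected excess under $\hat\nu_i$.

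\paragraph{Payoffs.}
The \emph{congestion} of job $j$ in an audit is $\sum_i\Pr[j\in X_i]$, conditional on that audit. Let $N$ be the largest congestion over all jobs and audits, and put $\zeta=\min\{1,(4\phi N-1)^+\}$. Let $\pi$ be a probability distribution on $\mathcal L\times J$, which serves as a price vector. For an action of machine $i$ with type $c$, define
\begin{align*}
b&=1+m\,\pi(Y), & x&=\sum_k2^k\,\nu_i\{\omega:\text{no witness is chosen for }(\omega,k)\},\\
f&=\text{the expected excess under }\nu_i, & \hat x&=\sum_k2^k\,\hat\nu_i\{\omega:\text{no witness is chosen for }(\omega,k)\}~.
\end{align*}
A witness certifies feasibility, so $f\le x$. The action's \emph{charge} and \emph{payoff} are
\begin{align}
\Gamma&=\E\bigl[c(O_i)+W+\zeta\,c(X_i)\bigr],\notag\\
\Pi&=\lambda b^\kappa+\gamma f-4\gamma(x+\hat x)-\chi_i(\hat x)-\Gamma,
\label{eq:payoff}
\end{align}
where the other machines follow their strategies, and
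\[
\chi_i(y)=(1+\bar f)\int_0^y\frac{\rho\,dz}{1/\rho+|z-\mu_i|},\qquad \mu_i=\E[\Phi_{i-1}]~.
\]
The term $\zeta c(X_i)$ is artificial. It substitutes for the audit when congestion is high, and we will prove that $\zeta=0$. The term $\gamma f$ compensates a machine when the level rises. We will use it to show that machines do not offer expensive bundles merely to avoid higher levels.

\paragraph{The fixed point.}
A \emph{configuration} consists of the strategies, the permit probabilities $\xi$, the score laws, the prices $\pi$, and the weights $u$. Put $\cov(k,j)=\sum_i\Pr[(k,j)\in Y_i]$. We require the following conditions.
\begin{enumerate}[label=(F\arabic*),itemsep=0pt]
\item For every type and permit, the strategy uses only actions that maximize $\Pi$, with the configuration held fixed.
\item $\xi(k,j)=\min\{1,(11-\cov(k,j)/L)^+\}$.
\item For each audit, machine $i$'s score law is the law of its threshold vector $(t_{ij})_{j\in J}$.
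\item $\pi$ is supported on pairs $(k,j)$ maximizing the congestion of $j$ in the level-$k$ witness audit.
\item $u$ maximizes $\sum_i\E[u_i(c_i)g_i(c_i)]$ among admissible weights, with the functions $g_i$ held fixed.
\end{enumerate}
The configurations form a compact convex set, and all quantities above are continuous in the configuration. Conditions (F2) and (F3) prescribe continuous maps. The other conditions maximize linear functions with continuous coefficients over fixed polytopes. Kakutani's theorem therefore gives a configuration satisfying all five conditions. We fix it from now on and consider only states of positive probability.

\subsection{The High-Level Proof Framework}

Call type $c$ of machine $i$ \emph{regular} if $g_i(c)\le1/Q$, and \emph{irregular} otherwise. The first lemma says that the offers usually complete a schedule at a low level.

\begin{lemma}[Completeness]
\label{lem:complete}
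We have $\bar f\le1$. Moreover,
\[
\sum_i\Pr[c_i\text{ is irregular}]\le1,\qquad \sum_i\E\bigl[g_i(c_i)\one[c_i\text{ is irregular}]\bigr]\le1/Q~.
\]
\end{lemma}

The second lemma controls each part of a machine's load.

\begin{lemma}[Soundness]
\label{lem:sound}
We have $\zeta=0$, and the expected total charge of the irregular machines is $O(\gamma)$. Conditional on any regular state of machine $i$, for every $k\in\mathcal L$:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $c_i(Y_i^k)\le\tau2^k$;
\item $\Pr[c_i(Z_i^k)>s\tau2^k/L]\le2^{-s}$ for every integer $s\ge1$;
\item $\E[(c_i(B_i)-2\tau2^K/p)^+]\le\gamma/m$.
\end{enumerate}
\end{lemma}

\begin{theorem}[Our main result]
\label{thm:main}
For every independent prior on monotone subadditive costs with dispersion $\Delta$, there is a BIC mechanism with approximation ratio at most
\[
\sqrt m\cdot2^{O(\sqrt{\log m})}\cdot\log_2^{23}(2\Delta)~.
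\]
\end{theorem}

\begin{proof}
The mechanism draws the permits and then draws an action for each machine from the strategy of its reported type. It pays each machine the first four terms of \eqref{eq:payoff}, which depend only on the action. It implements the final schedule, using the reported costs to choose the sets $F_i$ and the associated payments.

Since $\zeta=0$, a truthful machine's expected utility, given its permit and action, is its payoff. A false report has two effects. It changes the action, which cannot increase the payoff by (F1). It may also change the sets $F_i$ to ones that do not minimize the true value of $W$, which cannot help either. Hence the mechanism is BIC.

A machine's load is at most $c_i(O_i)+W$. The irregular machines therefore have expected total load $O(\gamma)$. For a regular machine, subadditivity, \eqref{eq:W}, and part (a) bound the load by
\[
c_i(X_i)+c_i(Y_i^K)+c_i(B_i)+W\le c_i(X_i)+(\gamma+1)2^K+(c_i(B_i)-2\tau2^K/p)^+~.
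\]
Parts (a) and (b) and a union bound show that, in a level-$k$ audit, the expected maximum of $c_i(X_i)$ over regular machines is $O(\tau2^k)$. All audits together contribute $O(Lp\tau)=O(\gamma)$. The second term has expectation $(\gamma+1)(1+\bar f)=O(\gamma)$. By part (c), the last terms sum to at most $\gamma$ in expectation. Thus the expected makespan is $O(\gamma)$, and \eqref{eq:ratio} gives the ratio.
\end{proof}

The next theorem, proved in Section~\ref{sec:lower}, shows that the exponent is optimal.

\begin{theorem}[Lower bound]
\label{thm:lower}
For all sufficiently large $m$ and every integer $1\le\ell\le m^{1/3}$, there is an independent prior on batch costs with dispersion at most $m2^{\ell+4}$ for which every BIC mechanism has approximation ratio $\Omega(\sqrt{m\ell}/\log^2m)$.
\end{theorem}

\section{The Cost of Changing an Action}

This section gives the two estimates used in our deviations. Fix a machine $i$ with type $c$ and a stance. Let $f$ be its expected excess, and put $\beta=\E[c(M_i)]$.

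\begin{lemma}[Effect of an audit]
\label{lem:audit}
Fix an audit. Let $h(X)$ be the expectation of $c(O_i)+W+\zeta c(X_i)$ in this audit when $X_i$ is set to $X$. For all $X'\subseteq X$,
\[
\phi\bigl(c(X)/6-c(X')-\beta\bigr)^+-f\le h(X)-h(X')\le2c(X\setminus X')+f~.
\]
\end{lemma}

\begin{proof}
The sets $R_i$, $M_i$, and $X_{-i}$ do not depend on $X_i$. By \eqref{eq:W}, the contribution of $W$ to $h$ always lies in $[0,f]$. Enlarging $X_i$ from $X'$ to $X$ increases each of $c(O_i)$ and $c(X_i)$ by an amount between $0$ and $c(X\setminus X')$. This proves the upper bound. It also proves the lower bound when $\zeta=1$, since then the artificial term increases by $c(X)-c(X')$.

Suppose that $\zeta<1$, so that $N\le1/(2\phi)$. Fix a job $j$ and let $a_s=\max_{i'}\Pr[t_{i'j}\ge s]$. By (F3), for $1\le s\le d$, any machine gives $j$ a score of at least $s$ with probability at most $\phi a_{s-1}$. Its score is independent of its audit set. Hence $a_s\le N\phi a_{s-1}\le a_{s-1}/2$. It follows that all thresholds $t_{ij}$, $j\in J$, are below $d$ with probability at least $1-|J|2^{-d}\ge5/6$.

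Condition on machine $i$ being privileged. Its sample $t'$ is an independent copy of its threshold vector. The sets $R'=\{j:t'_j\ge t_{ij}\}$ and $\{j:t_{ij}\ge t'_j\}$ have the same law, and their union is $J$. By subadditivity, $c(X\cap R')\ge c(X)/2$ with probability at least $1/2$. When all thresholds are below $d$, we have $R'\subseteq R_i$. Thus $\E[c(X\cap R_i)]\ge c(X)/6$ under this conditioning.

The increase in $c(O_i)$ is at least $c(X\cap R_i)-c(X')-c(M_i)$, and it is always nonnegative. Since the privilege is independent of $M_i$, the lower bound follows.
\end{proof}

In particular, adding witnesses $S_k(\omega)$ to an action increases its charge by at most
\begin{equation}
f+2\rho\sum_k\int c(S_k(\omega))\,d(\nu_i+\hat\nu_i)(\omega)~.
\label{eq:addwitness}
\end{equation}
Here $S_k(\omega)=\varnothing$ where no witness is added, and the audit probability $p_k$ cancels the factor $1/p_k$ in the sampling intensity.

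\begin{lemma}[Adding honest offers]
\label{lem:offers}
Replacing every $\mathcal A^k$ by $\mathcal A^k\cup\mathcal H_c^k$, while keeping the reserve and the chosen witnesses, increases the charge by at most $1+f$.
\end{lemma}

\begin{proof}
The audit sets do not change. If the base schedule changes, then it uses a newly available partition at a level $K'\le K$ with $K'<L$. Machine $i$'s part is a new offer, so it costs at most $2^{K'}\le2^K$. Its share of the reserved jobs does not grow, and the new value of $W$ is $0$. The charge therefore increases by at most $\E[2^K]=1+f$.
\end{proof}

\section{Completeness of the Offers}

We prove Lemma~\ref{lem:complete} by tracking the excess along the hybrids. We use the following inequality three times. If $0\le\Phi\le2^L$ and $\Sigma$ is a bounded random variable with $\Sigma\ge0$, then
\begin{equation}
\E[\Phi\Sigma]\le\E[\Phi]\bigl(\ln\E e^\Sigma+3L\bigr)+\eta/m~.
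\label{eq:entropy}
\end{equation}
To see this, put $a=\ln\E e^\Sigma+3L$ and take expectations in $\Phi(\Sigma-a)\le2^Le^{\Sigma-a}$. The right side has expectation $2^Le^{-3L}\le m^{-2}\le\eta/m$. For a sum $\Sigma$ of independent variables in $[0,1]$, we also use $\ln\E e^\Sigma\le2\E\Sigma$.

\subsection{Missing Witnesses}

Fix a state of machine $i$. Call $(\omega,k)$ \emph{missing} if the action chooses no witness for it, although level $k$ would be feasible with the same reserve and the honest offers. Put
\[
\delta_i=\sum_k2^k\nu_i\{\omega:(\omega,k)\text{ is missing}\},\qquad
\hat\delta_i=\sum_k2^k\hat\nu_i\{\omega:(\omega,k)\text{ is missing}\}~.
\]
Consider adding the honest offers and, for every missing pair $(\omega,k)$, a witness of cost at most $2^k$. Then $x$ decreases by $\delta_i$, and $\hat x$ decreases by $\hat\delta_i$. The value $f$ decreases by at most $\delta_i$, because every newly feasible pair was missing. By Lemma~\ref{lem:offers} and \eqref{eq:addwitness}, the charge increases by at most $1+2f+2\rho(\delta_i+\hat\delta_i)$. This deviation is not profitable, and $\rho\le\gamma$. Hence
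\begin{equation}
\gamma\hat\delta_i+\chi_i(\hat x)-\chi_i(\hat x-\hat\delta_i)\le1+2f~.
\label{eq:missing}
\end{equation}

Define
\[
V=2\eta+\sum_i\E\bigl[\hat\delta_i\one[i\text{ is unflagged}]\bigr]~.
\]
All offers in hybrid $0$ are honest, so $\Phi_0\le2\OPT$ and $\E\Phi_0\le2\eta$. Step $i$ changes the hybrid only when $i$ is unflagged, and a level that becomes infeasible in this step forms a missing pair. The increases of $\Phi_r$ therefore have expected sum at most $V-2\eta$. Consequently,
\begin{equation}
\E\max_r\Phi_r\le V,\qquad \sum_i\E(\Phi_{i-1}-\Phi_i)^+\le V,\qquad \E\Phi_0+\sum_i\E|\Phi_i-\Phi_{i-1}|\le2V~.
\label{eq:variation}
\end{equation}

\begin{lemma}
\label{lem:flags}
We have $\bar f\le3V$ and $\sum_i\E[u_i(c_i)g_i(c_i)]=O(L^2V)$.
\end{lemma}

\begin{proof}
Write $g_i=e_i+\hat e_i$ for the contributions of $\nu_i$ and $\hat\nu_i$. Condition on the types, permits, and actions, and suppose that $\sum_iu_i(c_i)\le10L$. Then $\sum_iw_i\le1/2$. With probability at least $1/2$, nobody is flagged, and $\Phi_m$ is the excess of the chosen stances. With probability at least $w_i/2$, only $i$ is flagged, and $\Phi_m$ is the excess when $i$ alone switches to its honest stance. These events are disjoint. The event $\sum_iu_i(c_i)>10L$ has probability at most $e^{2-10L}$. Therefore,
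\[
\bar f+\sum_i\E[w_ie_i]\le2\E\Phi_m+(m+1)2^Le^{2-10L}\le2V+\eta\le3V~.
\]
Next, $\E[w_i\hat e_i]=\E[\Phi_{i-1}\one[i\text{ is flagged}]]$. Apply \eqref{eq:entropy} to $\max_r\Phi_r$ and the number of flags. This gives $\sum_i\E[w_i\hat e_i]=O(LV)$. Multiplying by $20L$ proves the lemma.
\end{proof}

\subsection{The Total Influence of the Machines}

Put $y_i=\E[\Phi_{i-1}\mid\theta_i]$ and $y_i'=\E[\Phi_i\mid\theta_i]$.

\begin{lemma}
\label{lem:influence}
We have $\sum_i\E|y_i-\mu_i|=O(L\sqrt m\,V)$.
\end{lemma}

\begin{proof}
Let $s_i(\theta_i)$ be the sign of $y_i-\mu_i$ minus the mean of this sign. The variables $s_i$ are independent and centered, and each lies in an interval of length $2$. Moreover, $\E|y_i-\mu_i|=\E[\Phi_{i-1}s_i]$. With $D_0=\Phi_0$ and $D_r=\Phi_r-\Phi_{r-1}$, we obtain
\[
\sum_i\E|y_i-\mu_i|=\sum_{r=0}^{m-1}\E\Bigl[D_r\sum_{i>r}s_i\Bigr]\le\sqrt m\sum_{r=0}^{m-1}\E\bigl[|D_r|\Sigma_r\bigr],
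\qquad \Sigma_r=\frac1{\sqrt m}\Bigl|\sum_{i>r}s_i\Bigr|~.
\]
Hoeffding's lemma gives $\E e^{\Sigma_r}\le2e^{1/2}$. Now apply \eqref{eq:entropy} to each term and use \eqref{eq:variation}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:complete}]
We bound the terms of $V$ in two groups. Let $f_i=\E[2^K-1\mid\theta_i]$ be the value of $f$ for machine $i$'s action.

First consider the states with $f_i>1+4\bar f$. Let $\Sigma$ count the machines in such states, and let $F$ be the expected sum of their values $f_i$. Then $F\ge4\bar f\,\E\Sigma$, while \eqref{eq:entropy} gives
\[
F=\E[(2^K-1)\Sigma]\le\bar f(2\E\Sigma+3L)+\eta/m~.
\]
Thus $F\le6L\bar f+2\eta/m=O(LV)$. In these states, \eqref{eq:missing} gives $\hat\delta_i\le3f_i/\gamma$. They contribute $O(LV/\gamma)$ to $V$.

Now consider an unflagged state with $f_i\le1+4\bar f$. Since $1+2f_i\le8(1+\bar f)$, inequality \eqref{eq:missing} gives
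\[
\int_{\hat x-\hat\delta_i}^{\hat x}\frac{\rho\,dz}{1/\rho+|z-\mu_i|}\le8~.
\]
Witnesses certify feasibility, so $\hat x\ge y_i'$. A pair that has no witness and is not missing is infeasible with honest offers, so $\hat x-\hat\delta_i\le y_i$. Every $z$ in the interval of integration therefore satisfies
\[
|z-\mu_i|\le|y_i-\mu_i|+(y_i-y_i')^++\hat\delta_i~.
\]
Since $\rho\ge16$, it follows that
\[
\hat\delta_i\le\frac{16}\rho\Bigl(\frac1\rho+|y_i-\mu_i|+(y_i-y_i')^+\Bigr)~.
\]

Sum over the machines, and use \eqref{eq:variation}, Lemma~\ref{lem:influence}, and $m/\rho^2=\eta$. Together, the two groups give
\[
V\le18\eta+O(L\sqrt m/\rho)\,V\le18\eta+V/2~,
\]
because $L\sqrt m/\rho\le C^{-1/2}$. Hence $V\le36\eta$. Lemma~\ref{lem:flags} now gives $\bar f\le1$ and
\[
\sum_i\E[u_i(c_i)g_i(c_i)]=O(L^2\eta)\le1/Q~.
\]
By (F5), this bound holds for all admissible weights. If the irregular types had total probability greater than $1$, their indicator scaled to total mass $1$ would violate it. Their indicator is therefore admissible, which proves both remaining claims.
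\end{proof}

\section{Soundness of the Offers}

We prove Lemma~\ref{lem:sound} in four steps: we bound the charge, the witnesses, the congestion, and the offered bundles. Fix a state of machine $i$, and write $c=c_i$, $g=g_i(c)$, and
\[
\Lambda=\lambda b^\kappa\le2\lambda m^\kappa~.
\]
Since $\bar f\le1$, the slope of $\chi_i$ is at most $2\rho^2$, and $0\le\chi_i\le O(\rho L)$ on $[0,2^L]$. Since $f\le x$, the payoff of the chosen action is at most $\Lambda-3\gamma f-\Gamma$.

\subsection{Comparison with Honest Actions}

Any stance whose offers contain the honest offers admits the following \emph{honest witnesses}. On a context $\omega$, let $k_0$ be the level $K$ obtained with the honest stance. For $k_0\le k<L$, restrict a level-$k_0$ partition of that profile to the jobs that are unreserved at level $k$. Machine $i$'s part is a witness of cost at most $2^{k_0}$. With these witnesses, $x+\hat x=g$, and \eqref{eq:addwitness} is at most $g+2\rho L(2+g)$. The resulting action thus has payoff at least
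\begin{equation}
\lambda\bigl(1+m\pi(Y')\bigr)^\kappa-\Gamma_0-O(\rho L+\gamma g)~,
\label{eq:honest}
\end{equation}
where $Y'$ is the reserve of the stance and $\Gamma_0$ is its charge without witnesses.

Apply this to the honest offers and a permitted reserve $Y'=\{k\}\times S$. The expected excess is at most $g$. Hence $\E[c(B_i)+W]\le1+2g$, and the reserve is used in the base schedule with probability at most $(1+g)2^{-k}$. The reserve audits contribute at most $4p2^{-k}c(S)$. Comparing with the chosen action gives
\begin{equation}
\Gamma+3\gamma f+\lambda\bigl(1+m\pi(\{k\}\times S)\bigr)^\kappa\le\Lambda+(2+g)2^{-k}c(S)+O(\rho L+\gamma g)~.
\label{eq:global}
\end{equation}

Taking $S=\varnothing$ shows that $\Gamma=O(\gamma+\gamma g)$. By Lemma~\ref{lem:complete}, the irregular machines have expected total charge $O(\gamma)$.

From now on, let the state be regular. Then $\gamma g\le\rho$, so the error term in \eqref{eq:global} is at most $\lambda$. Taking $S=\varnothing$ again gives
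\begin{equation}
\Gamma\le\Lambda,\qquad f\le1,\qquad \beta\le2\Lambda~.
\label{eq:regular}
\end{equation}
The last bound holds because no audit is held with probability at least $1/2$, and then $O_i=M_i$. Inequality \eqref{eq:global} also shows that, whenever $\{k\}\times S$ is permitted,
\begin{equation}
c(S)\le126\Lambda2^k\quad\Longrightarrow\quad\pi(\{k\}\times S)\le380^{1/\kappa}\,b/m~.
\label{eq:price}
\end{equation}

In the level-$k$ reserve audit, $p_kh(Y^k)\le\Gamma\le\Lambda$. Lemma~\ref{lem:audit} with $X'=\varnothing$ gives
\[
c(Y^k)\le6\beta+6(\Lambda/p_k+1)/\phi\le\tau2^k~.
\]
This proves part (a).

\subsection{Witnesses Are Inexpensive}

\begin{lemma}
\label{lem:witness}
For every $k\in\mathcal L$, we have $\E[c(Z_i^k)]\le13\Lambda2^k$. Every chosen level-$k$ witness on a context of positive measure under $\nu_i+\hat\nu_i$ costs at most $100\Lambda2^k$.
\end{lemma}

\begin{proof}
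Consider keeping the reserve, deleting all witnesses, adding the honest offers, and then choosing honest witnesses. By Lemma~\ref{lem:audit}, the deletion reduces the charge by at least $p_k\phi(\E[c(Z_i^k)]/6-\beta)-f$. Adding the offers increases it by at most $2$. By \eqref{eq:honest} and (F1),
\[
p_k\phi\bigl(\E[c(Z_i^k)]/6-\beta\bigr)=O(\rho L)~.
\]
Since $\beta\le2\Lambda$ and $\lambda=C\rho L/(p\phi)$, the first claim follows.

Let $\mathcal B$ be the set of contexts whose level-$k$ witness costs more than $100\Lambda2^k$, and put $\delta=(\nu_i+\hat\nu_i)(\mathcal B)$. Let $\mathcal E$ be the event that the Poisson sample meets $\mathcal B$. Markov's inequality gives $\Pr[\mathcal E]\le13/100$. Therefore
\[
\Pr[\mathcal E]=1-e^{-\rho\delta/p_k}\ge\rho\delta/(2p_k)~.
\]
The union $Z'$ of the sampled witnesses outside $\mathcal B$ is independent of $\mathcal E$, and $\E[c(Z')]\le13\Lambda2^k$. By Lemma~\ref{lem:audit}, deleting the level-$k$ witnesses on $\mathcal B$ reduces the charge by at least
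\[
p_k\Pr[\mathcal E]\Bigl(\phi\bigl(\tfrac{100}6-13-2\bigr)\Lambda2^k-1\Bigr)\ge\tfrac12\rho\phi\lambda2^k\delta=\frac{\rho^22^k\delta}{2p^2}~.
\]
The other terms of the payoff decrease by at most $(4\gamma+2\rho^2)2^k\delta\le6\rho^22^k\delta$. The deletion would be profitable unless $\delta=0$.
\end{proof}

Give the sampled contexts independent uniform arrival times in $[0,1]$, and group their witnesses into consecutive \emph{blocks}. Close a block as soon as its union costs more than $26\Lambda2^k$. Every block then costs at most $126\Lambda2^k$. After a block closes, the remaining arrivals form a fresh Poisson process on a shorter interval. Another block therefore closes with conditional probability at most $\Pr[c(Z_i^k)>26\Lambda2^k]\le1/2$. Thus $Z_i^k$ is the union of $G$ blocks, where
\begin{equation}
\Pr[G>s]\le2^{-s},\qquad \E[G]\le2~.
\label{eq:blocks}
\end{equation}
Since $126\Lambda\le\tau/L$, this proves part (b).

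\subsection{Congestion Is Low}

We now show that $N\le1/(4\phi)$, and hence $\zeta=0$.

If $\cov(k,j)>11L$, then (F2) forbids reserving $(k,j)$, a contradiction. Thus $\cov\le11L$ everywhere, and the congestion in every reserve audit is at most $11L^2$.

Suppose that $\cov(k,j)>10L$. A level-$k$ witness can contain $j$ only if no machine in its context reserves $(k,j)$. The machines in a context are independent, and a flag removes a reserve with conditional probability at most $1/2$. Under either $\nu_i$ or $\hat\nu_i$, this event therefore has probability at most $e^{-(10L-1)/2}\le e^{-4L}$. The congestion of $j$ in the level-$k$ witness audit is at most
\[
m\cdot(\rho/p_k)\cdot2e^{-4L}\le2m^32^Le^{-4L}<1~.
\]

Let $N'$ be the largest congestion in a witness audit, and assume $N'\ge1$. By (F4) and the preceding bound, every pair in the support of $\pi$ has $\cov\le10L$. By (F2), it is always permitted. We may therefore apply \eqref{eq:price} to the part of each block that has positive price. With \eqref{eq:blocks}, a regular state satisfies
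\[
\sum_k\E\bigl[\pi(\{k\}\times Z_i^k)\bigr]\le2L\cdot380^{1/\kappa}\,b/m~.
\]
For an irregular state, the left side is at most $1$. The expected sum of $b/m$ over all machines is $1+\sum_{k,j}\pi(k,j)\cov(k,j)\le12L$. Using (F4) and Lemma~\ref{lem:complete}, we obtain
\[
N'=\sum_i\sum_k\E\bigl[\pi(\{k\}\times Z_i^k)\bigr]\le1+24L^2\cdot380^{1/\kappa}~.
\]
Since $1/\kappa\ge1$ and $C$ is large, all congestions are at most $C^{1/\kappa}L^2/4=1/(4\phi)$.

\subsection{Expensive Offers Are Rarely Used}

It remains to prove part (c). An offer need not be a witness, so this requires one more deviation. For $z\in[\tau/p,2\tau/p]$, replace each $\mathcal A^k$ by $\{S\in\mathcal A^k:c(S)\le z2^k\}$. By Lemma~\ref{lem:witness}, all witnesses on contexts of positive measure survive, and we discard the others. The values $b,x,\hat x$ and the distribution of the audit sets do not change.

Condition on the other machines' states. The base schedule changes only if $c(B_i)>z2^K$, so suppose that this holds. Before the deviation, the conditional charge is at least $(1-4p)c(B_i)$. Let $K'\ge K$ be the new level. By part (a) and \eqref{eq:W}, the new value of $c(M_i)+W$ is at most $(z+\tau)2^{K'}$. The audit set is independent of the conditioning. By part (a) and Lemma~\ref{lem:witness}, it adds at most $2Lp\tau\le\tau$ in expectation.

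The term $\gamma f$ pays an additional $\gamma(2^{K'}-2^K)$ on this profile, and $\gamma\ge z+\tau$. The new charge minus this compensation is therefore at most
\[
(z+\tau)2^K+\tau\le(1+2p)z2^K~.
\]
Since the deviation is not profitable,
\[
\E\Bigl[\bigl((1-4p)c(B_i)-(1+2p)z2^K\bigr)\one[c(B_i)>z2^K]\Bigr]\le0~.
\]

Put $H(z)=\E[(c(B_i)-z2^K)^+]$. This function is piecewise linear, with right derivative $H'(z)=-\E[2^K\one[c(B_i)>z2^K]]$. The last inequality implies $H(z)\le-12pzH'(z)$. Thus $z^{1/(12p)}H(z)$ is nonincreasing on $[\tau/p,2\tau/p]$. Since $1/(12p)\ge L$,
\[
H(2\tau/p)\le2^{-L}H(\tau/p)\le2^{-L}\beta\le\gamma/m~.
\]
This proves part (c) and completes the proof of Lemma~\ref{lem:sound}. \qed

\section{Lower Bound for Batch Costs}
\label{sec:lower}

We prove Theorem~\ref{thm:lower}. The notation in this section is independent of the upper bound. Let $T=\lceil\sqrt{m\ell}\rceil$, let $H\in[T,2T)$ be a power of two, and put $\delta=2^{-\ell-4}$ and $S=\log_2(H/\delta)$. For large $m$, we have $H\le m$ and $S=o(T)$.

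\paragraph{The instance.}
For an integer $R\ge0$ to be chosen later, the jobs are the vectors $d\in\mathbb Z_{\ge0}^m$ with $\sum_id_i\le R$. Each machine's type is independent and uniform among $T$ \emph{capacity types} $\tau=0,\ldots,T-1$ and $S+1$ \emph{flat types} $z_s=\delta2^s$, $s=0,\ldots,S$. If $d_i\ge2T$, job $d$ takes time $H$ on machine $i$. Otherwise, it takes time $z_s$ for flat type $z_s$, and time
\[
\min\Bigl\{H,\max\Bigl\{\delta,\binom{u+1}2\Bigr\}\Bigr\},\qquad u=(d_i+1-\tau)^+,
\]
for capacity type $\tau$. A bundle costs the maximum time of its jobs. Since $\delta\le\OPT\le H$, the dispersion is at most $m2^{\ell+4}$.

The \emph{effort} $a_i$ of machine $i$ is $1+\max d_i$ over its bundle, or $0$ if the bundle is empty. The effort determines the machine's cost. Every schedule has $\sum_ia_i>R$, since otherwise the job $d=a$ would be unassigned. Conversely, if $\sum_ia_i>R$, every job has a coordinate with $d_i<a_i$, so some schedule has efforts at most $a$.

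Let $\Sigma$ be the sum of the machines' capacities, where a flat type counts as $2T$. Put $q_R=\Pr[\Sigma\le R-m]$.

\subsection{The Makespan of a BIC Mechanism}

Order the types in the cycle $0,1,\ldots,T-1,z_0,\ldots,z_S,0$. Define a machine's \emph{drop} as the cost of its bundle minus the cost of the same bundle for the next type. BIC implies that the next type's interim utility exceeds the current type's by at least the current type's expected drop. Summing around the cycle shows that each machine's expected drop is at most $0$.

Let $D$ be the makespan. Capacity types have nonnegative drops. If $D<H$, the drop of capacity type $\tau$ is at least $(a_i-\tau)^+/2$, and flat types have effort at most $2T$. In that case, the positive drops sum to at least $(R-\Sigma)/2$.

A negative drop occurs only for a flat type $z_s$ whose load is $z_s$, and it equals $-z_s$. Let $n_s$ count the machines of type $z_s$. The negative drops have total magnitude at most
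\[
\sum_{s:z_s\le D}z_sn_s\le\frac{20m}TD+H\sum_s(n_s-10m/T)^+~.
\]
Since $\E e^{n_s}\le e^{2m/T}$ and $m/T\ge m^{1/3}/2$, the last term has expectation at most $H(S+1)e^{-8m/T}\le\delta$. Hence
\[
\frac m2\Pr[\Sigma\le R-m,\ D<H]\le\frac{20m}T\E[D]+\delta~.
\]
Also, $\Pr[D\ge H]\le\E[D]/T$. It follows that
\begin{equation}
q_R\ge\delta\quad\Longrightarrow\quad\E[D]\ge Tq_R/82~.
\label{eq:lower}
\end{equation}

\subsection{Choosing an Instance with a Small Optimum}

For $\delta\le z<H$, define $\Sigma_z$ like $\Sigma$, but count flat types above $z$ as $0$. At cost at most $z$, a capacity type can supply effort $\tau+\lfloor\sqrt z\rfloor$, and a flat type $z_s\le z$ can supply $2T$. Except with probability $e^{-\Omega(m)}\le\delta/H$, at least $m/2$ machines have capacity types. Therefore,
\[
\E[\OPT]\le2\delta+I_R,\qquad I_R=\int_\delta^H\Pr\bigl[\Sigma_z+m\lfloor\sqrt z\rfloor/2\le R\bigr]\,dz~.
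\]
We find $R$ with $q_R\ge\delta$ and $I_R=O(\log^2m)\,q_R$ by averaging with exponential weights. Put $\theta=1/(16m\log_2m)$ and $Z=\E e^{-\theta\Sigma}$.

Let $n(z)\le1+\log_2(H/z)$ be the number of flat types above $z$. Changing their capacities to $0$ multiplies each machine's factor in $Z$ by at most $1+(n(z)/T)\cdot2\theta Te^{2\theta T}\le1+4\theta n(z)$. Hence
\[
\E e^{-\theta\Sigma_z}\le Ze^{4\theta mn(z)}\le2Z\max\{1,z^{-1/2}\}~.
\]
Summing a geometric series gives
\begin{equation}
(1-e^{-\theta})\sum_{R\ge0}e^{-\theta R}I_R\le2Z\int_0^\infty\max\{1,z^{-1/2}\}e^{-\theta m\lfloor\sqrt z\rfloor/2}\,dz=O(Z\log^2m)~.
\label{eq:sumI}
\end{equation}

Let $R_0$ be the least integer with $q_{R_0}\ge\delta$. The event $\mathcal E=\{\Sigma+m<R_0\}$ has probability less than $\delta$. Cauchy--Schwarz, Hoeffding's lemma, and $Z\ge e^{-\theta\E\Sigma}$ give
\[
\E[e^{-\theta\Sigma}\one_{\mathcal E}]\le\sqrt\delta\,Ze^{m\theta^2T^2}\le2^{-\ell/2-2}e^{\ell/64}Z\le Z/2~.
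\]
Consequently,
\[
(1-e^{-\theta})\sum_{R\ge R_0}e^{-\theta R}q_R\ge e^{-\theta m}\,\E[e^{-\theta\Sigma}(1-\one_{\mathcal E})]\ge Z/4~.
\]
Comparing with \eqref{eq:sumI}, some $R\ge R_0$ satisfies $I_R=O(\log^2m)\,q_R$. For this $R$, we have $\E[\OPT]=O(\log^2m)\,q_R$. By \eqref{eq:lower}, every BIC mechanism has ratio $\Omega(T/\log^2m)$. \qed

\section{Conclusion}

Bayesian incentives reduce the loss in scheduling from linear to $m^{1/2+o(1)}$ for all subadditive costs and all priors of dispersion $2^{m^{o(1)}}$. The reason is that a Bayesian mechanism can test a machine on many instances that did not occur, and subadditivity keeps this test affordable.

Three questions are not answered here. For unrestricted dispersion, our results leave the optimal exponent between $2/3$ and $1$. For additive costs, we prove only the upper bound. Finally, our construction is an existence proof, and we make no claim about its running time.

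\paragraph{AI disclosure.}
The proofs and text of this paper were produced by an AI model.

\end{document}
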